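# The attractor dimension of the 2D Navier–Stokes equations: growth at a fixed force and the sharp two-thirds law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the global attractor of the Navier–Stokes equations on a fixed two-dimensional torus. We construct a smooth force, independent of the viscosity ν, for which its dimension tends to infinity as ν → 0. For a fixed continuous force we obtain the largest possible exponent: the dimension is $\nu^{-4/3+o(1)}$. If the conserved mean velocity has a nonzero vertical component, the force $(\cos y+\cos 2y,0)$ already gives dimension at least of order $\nu^{-1/2}$. We also remove the logarithm from the Constantin–Foias–Temam upper bound: the fractal dimension is always at most $10G^{2/3}$, where $G$ is the Grashof number.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\|\cdot\|$ denote the $L^2$ norm or the operator norm on $L^2$. Consider
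$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0,\qquad (x,y)\in\mathbb T^2. \tag{1}$$
The force $f\in L^2$ is time-independent, divergence-free and of mean zero. The mean velocity $m=(m_1,m_2)$ is conserved, and the usual convention is $m=0$. For each $m$ there is a global attractor $\mathcal A=\mathcal A(\nu,f,m)$. Its Hausdorff and fractal dimensions satisfy $\dim_H\mathcal A\le\dim_F\mathcal A$. The Grashof number is $G=\|f\|/\nu^2$.

### Previous results

**Upper bounds.** Constantin, Foias and Temam [CFT] proved in 1988 that, for large $G$,
$$\dim_F\mathcal A\le CG^{2/3}(1+\log G)^{1/3}. \tag{2}$$
Doering and Gibbon [DG] gave a proof in vorticity variables. Estimate (2) is still the bound quoted in recent work [KISZ, MGV, BKGP].

**Lower bounds.** Babin and Vishik [BV], building on Meshalkin and Sinai [MS], obtained large dimension by elongating the torus. On a fixed torus, Liu [L] found for each large $G$ a force with $\dim_H\mathcal A\ge\kappa G^{2/3}$. Kostianko, Ilyin, Stone and Zelik [KISZ] obtained the same order, also in bounded domains, from arrays of well-separated unstable vortices. In these constructions the domain or the shape of the force changes as $G\to\infty$. For a fixed force, Cadiot [C] recently proved chaotic dynamics at one specified viscosity and nearby.

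To my knowledge, two questions have remained open.

1. On a fixed torus and with a **fixed force**, can $\dim\mathcal A$ tend to infinity as $\nu\to0$? This is the global-attractor form of Kolmogorov's question on the growth of dimension with the Reynolds number; see Arnold [A]. It cannot happen for every force, by Marchioro's example [M].
2. Is the logarithm in (2) necessary?

### New results

We answer both questions.

**Theorem 1 (fixed force, zero mean velocity).** Let $m=0$.

(a) For every real $s\ge0$ there is a force $f=(F(y),0)\in C^s$ such that, for all sufficiently small $\nu$,
$$\dim_H\mathcal A\ge \nu^{-4/(3+s)}|\log\nu|^{-4}.$$

(b) For every positive function $\theta$ with $\theta(\nu)\to0$ as $\nu\to0$, there is a force $f=(F(y),0)\in C^\infty$ such that $\dim_H\mathcal A\ge\nu^{-\theta(\nu)}$ for all sufficiently small $\nu$.

Taking $\theta=|\log\nu|^{-1/2}$ gives a single smooth force with $\dim_H\mathcal A\to\infty$.

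**Theorem 2 (fixed force, with cross-flow).** Let $m_2\ne0$ and $f=(F(y),0)$, where $F\in C^\infty(\mathbb T)$, $\int F=0$ and $\int F^3\ne0$. Then there is $\kappa>0$ such that
$$\dim_H\mathcal A\ge\kappa\nu^{-1/2}$$
for all sufficiently small $\nu$. For example, one may take $F=\cos y+\cos2y$.

To state the upper bound, let $\omega=\operatorname{curl}u$ and put
$$Z=\limsup_{t\to\infty}\ \sup_{\omega(0)\in\mathcal A}\ \frac1t\int_0^t\|\nabla\omega(\tau)\|^2d\tau .$$

**Theorem 3 (no logarithm).** For all $\nu$, $f$ and $m$,
$$\dim_F\mathcal A\le10\,(Z/\nu^2)^{1/3}\le10\,G^{2/3}.$$

Theorem 3 has three consequences.

- With Liu's theorem, it shows that the largest possible dimension at Grashof number at most $G$ is comparable to $G^{2/3}$ as $G\to\infty$.
- The exponent in Theorem 1(a) is optimal for $s=0$. For that fixed continuous force, $\log\dim\mathcal A/|\log\nu|\to4/3$ for both dimensions.
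- If $\eta=\nu Z/4\pi^2$ is the enstrophy dissipation rate and $k_\eta=(\eta/\nu^3)^{1/6}$ is Kraichnan's wavenumber, then $\dim_F\mathcal A\le35k_\eta^2$.

We make no claim about minimal attractors, which appear in stronger forms of Kolmogorov's question. We also do not obtain a power law for a $C^\infty$ force when $m=0$.

### Method

The lower bounds use the scheme by which Rakotomalala and de Wit [RW] bound the attractor dimension of a kinetic model of ant trails. They find an inviscid instability on each spatial Fourier mode. They carry it to small viscosity by factoring the resolvent and following a Riesz projection, a step they adapt from [ABC]. They then add up the modes and apply an unstable manifold theorem.

In [RW], fixed parameters give finitely many unstable modes, and the viscosity threshold is not quantified. We construct single flows with infinitely many inviscid instabilities, and we make the viscous perturbation uniform in the number of modes. The use of well-separated copies of one unstable structure follows [KISZ]. The staircase that decouples infinitely many scales in Section 3, and the cross-flow instability in Section 4, appear to be new.

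The proof of Theorem 3, in Section 5, is independent of this scheme.

## 2. Standard tools

Write $u=m+v[\omega]$, where $v[\omega]=(-\partial_y,\partial_x)\Delta^{-1}\omega$. We regard $\mathcal A$ as a subset of the space $\dot L^2$ of mean-zero vorticities. By parabolic smoothing, its dimensions are the same in the energy norm.

The attractor is the union of the bounded complete trajectories. It is bounded in $H^1$, and the semigroup is uniformly differentiable on it [T]. These facts are unaffected by $m$, because $m\cdot\nabla$ is skew-adjoint and commutes with $\Delta$. The linearized operator is
$$L_\omega\varphi=\nu\Delta\varphi-u\cdot\nabla\varphi-v[\varphi]\cdot\nabla\omega .$$

**Volume contraction** ([CFT, T]; in this form, Chepyzhov and Ilyin [CI]). Put
$$Q(N)=\limsup_{t\to\infty}\sup_{\omega(0)\in\mathcal A}\frac1t\int_0^t\sup_{\{\varphi_j\}}\sum_{j=1}^N\langle L_{\omega(\tau)}\varphi_j,\varphi_j\rangle\,d\tau,$$
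where the inner supremum is over families in $H^1$ that are orthonormal in $\dot L^2$. If $Q(N)\le a-bN^2$ for all $N\ge1$, with $a\ge0$ and $b>0$, then
$$\dim_F\mathcal A\le\sqrt{a/b}. \tag{3}$$

**Lemma 1** (see [BV], [H, Chapter 5], [RW, Appendix]). Let $\omega_*\in C^1$ be a steady state. If $L_{\omega_*}$ has $n$ eigenvalues with positive real part, counted with algebraic multiplicity, then $\dim_H\mathcal A\ge n$.

*Proof.* Put $L=L_{\omega_*}$. The operator $-L$ is sectorial with compact resolvent. The nonlinearity $\mathcal N(\varphi)=-v[\varphi]\cdot\nabla\varphi$ is a bounded quadratic map $H^1\to L^2$. Let $\Pi$ be the spectral projection onto the real $n$-dimensional unstable space.

For every small $\xi\in\operatorname{Ran}\Pi$, the Lyapunov–Perron equation
$$\varphi(t)=e^{tL}\xi-\int_t^0e^{(t-\tau)L}\Pi\mathcal N(\varphi)\,d\tau+\int_{-\infty}^te^{(t-\tau)L}(1-\Pi)\mathcal N(\varphi)\,d\tau$$
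has a solution on $(-\infty,0]$ that decays exponentially in $H^1$ as $t\to-\infty$. This is the contraction argument in the cited references.

Then $\omega_*+\varphi$ extends to a bounded complete trajectory, and $\Pi\varphi(0)=\xi$. So $\Pi(\mathcal A-\omega_*)$ contains an $n$-dimensional ball. Lipschitz maps do not increase Hausdorff dimension. ∎

For a steady flow $u_*=(W(y),c)$ and an integer $k\ge1$, the linearized operator acts on $e^{ikx}\varphi(y)$ by
$$L_k=-\nu D_k-c\,\partial_y-ik\,(W+W''D_k^{-1}),\qquad D_k=k^2-\partial_y^2. \tag{4}$$
The numbers of unstable eigenvalues for different $k$ add.

## 3. Proof of Theorem 1

### 3.1 One unstable jet

**Lemma 2.** There are $P\in C_c^\infty((-2,2))$ with $0\le P\le1$, a number $\alpha_1>1$, and a circle $\Gamma\subset\{\operatorname{Im}\zeta>0\}$ with the following property. For $\alpha\in[1,\alpha_1]$, the operator
$$T_\alpha\varphi(z)=P(z)\varphi(z)+P''(z)\int_{-2}^2\frac{e^{-\alpha|z-z'|}}{2\alpha}\varphi(z')\,dz'$$
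on $L^2(-2,2)$ has a uniformly bounded resolvent on $\Gamma$, and its Riesz projection for $\Gamma$ is nonzero.

*Proof.* For $\operatorname{Im}\zeta>0$, consider Rayleigh's equation
$$(P-\zeta)(\psi-\psi'')+P''\psi=0\quad\text{on }\mathbb R. \tag{5}$$
With $\psi=(P-\zeta)\xi$, it is equivalent to
$$\xi'=(P-\zeta)^{-2}\chi,\qquad \chi'=(P-\zeta)^2\xi .$$
This equivalence also holds for continuous piecewise linear $P$.

For real $P$ supported in $(-2,2)$, solve this system with $\xi(-2)=1$ and $\chi(-2)=\zeta^2$. Put $\mathcal E_P(\zeta)=\chi(2)+\zeta^2\xi(2)$. Then (5) has a nonzero solution decaying at both ends exactly when $\mathcal E_P(\zeta)=0$.

The function $\mathcal E_P$ is holomorphic. It is not identically zero, since $\zeta^{-2}\mathcal E_P(\zeta)\to2e^4$ as $\zeta\to i\infty$. Uniform convergence of profiles implies locally uniform convergence of $\mathcal E_P$.

First take Rayleigh's triangular jet $P=(1-|z|)_+$. The function
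$$\psi=Ae^{-|z|}+B(e^{-|z-1|}+e^{-|z+1|})$$
solves (5) if $(1-\zeta)A=A+2e^{-1}B$ and $2\zeta B=e^{-1}A+(1+e^{-2})B$. A nonzero solution exists when
$$2\zeta^2-(1+e^{-2})\zeta+2e^{-2}=0.$$
Since $1+e^{-2}<4/e$, one root has positive imaginary part. By Hurwitz's theorem, a sufficiently close mollification $P$ of the triangular jet also has a zero $\zeta_0$ of $\mathcal E_P$ in the upper half-plane.

For this $P$ and the corresponding $\psi$, the function $\psi-\psi''$ is an eigenfunction of $T_1$ with eigenvalue $\zeta_0$. The operator $T_1$ is a compact perturbation of a bounded self-adjoint operator, so $\zeta_0$ is isolated in its spectrum. Let $\Gamma$ be a small circle around $\zeta_0$. The lemma follows from the norm continuity of $T_\alpha$ in $\alpha$. ∎

### 3.2 The force

For $i\ge4$ put
$$K_i=2^i,\qquad h_i=2^{-i},\qquad d_i=\frac1{2i(i+1)}.$$
Choose amplitudes $a_i>0$ such that
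$$1\ge a_iK_i^2\searrow0,\qquad a_i\ge2^{-i^2}\ \text{ for large }i. \tag{6}$$

We use the step function $S(t)=e^{-1/t}/(e^{-1/t}+e^{-1/(1-t)})$ on $[0,1]$. Its denominator is smooth and positive, so
$$S(1-t)=1-S(t),\qquad S(t)\le Ce^{-1/t},\qquad |S^{(n)}(t)|\le C_nt^{-2n}S(t). \tag{7}$$

Split $[\frac1{i+1},\frac1i]$ into its left half $J_i$, a *ramp*, and its right half $I_i$, a *plateau*. Both have length $d_i$. Define an even staircase $U_0$ on $[-\pi,\pi]$ by
$$U_0=h_i\ \text{ on }I_i,\qquad U_0\big(\tfrac1{i+1}+td_i\big)=h_{i+1}(1+S(t))\quad(0\le t\le1),$$
with $U_0(0)=0$ and $U_0=h_4$ on $[\frac14,\pi]$. Since $h_id_i^{-n}\to0$ for every $n$, we have $U_0\in C^\infty(\mathbb T)$.

In $I_i$ choose $M_i=\lfloor d_iK_i/i\rfloor$ non-overlapping intervals of length $i/K_i$. Call them *cells*, and denote their centres by $y_{i,l}$. Put one jet in each cell:
$$U(y)=U_0(y)+\sum_{i\ge4}a_i\sum_{l=1}^{M_i}P\big(K_i(y-y_{i,l})\big).$$
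The jets are supported in disjoint intervals. Hence, for real $r\ge0$,
$$a_iK_i^r\to0\quad\Longrightarrow\quad U\in C^r(\mathbb T). \tag{8}$$
In particular $U\in C^2$.

Set $f=(-U'',0)$, which does not depend on $\nu$. If $\bar U$ is the mean of $U$, then $u_*=(\nu^{-1}(U-\bar U),0)$ is a mean-zero steady solution of (1).

**Proposition 3.** There are $\mu_0\in(0,1]$, $\kappa>0$ and $j_0$ such that
$$j\ge j_0,\quad \nu^2\le\mu_0\,a_j/K_j\quad\Longrightarrow\quad \dim_H\mathcal A(\nu,f,0)\ge\kappa K_j^2/j^3 .$$

The unstable waves on plateau $j$ have phase speed close to $h_j$, measured in the units of $U$. The other plateaus move at different speeds, and this makes their influence small. Sections 3.3–3.5 prove the proposition.

### 3.3 Rescaling and separation of scales

Fix a large $j$ and an integer $k$ with $\alpha=k/K_j\in[1,\alpha_1]$. On the circle $\mathbb R/2\pi K_j\mathbb Z$, with variable $z=K_jy$, put
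$$V(z)=\frac{U(y)-h_j}{a_j},\qquad D=\alpha^2-\partial_z^2,\qquad R=D^{-1}.$$
By (4),
$$L_k=-\frac{ik}{\nu}\Big[h_j-\bar U+a_j\big(V+V''R-i\mu D\big)\Big],\qquad \mu=\frac{\nu^2K_j}{\alpha a_j}. \tag{9}$$
So every eigenvalue of $V+V''R-i\mu D$ inside $\Gamma$ gives an unstable eigenvalue of $L_k$.

Below, constants are independent of $j$, $\mu$, $\alpha\in[1,\alpha_1]$ and $\zeta\in\Gamma$. The notation $o(1)$ refers to $j\to\infty$, uniformly in the other parameters. We have
$$\|Rg\|_{H^2}\le C\|g\|,\qquad \|DqR\|\le C\|q\|_{W^{2,\infty}}. \tag{10}$$

Write $V''=b_0+b_1+b_2$, where:

- $b_0$ is the part of $V''$ on the plateau $I_j$;
- $b_2$ is the part on the plateaus $I_i$ with $i>5j/4$;
- $b_1$ is the rest.

Put $q_0=b_0/(V-\zeta)$ and $q_1=b_1/(V-\zeta)$.

**Lemma 4.** We have $\|q_0\|_{W^{2,\infty}}\le C$, $\|q_1\|_{W^{2,\infty}}=o(1)$ and $\|b_2R\|=o(1)$.

*Proof.* On the rescaled $I_j$, the function $V$ is a sum of disjoint translates of $P$. This gives the first bound.

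For the second, consider the ratios
$$\varrho_n=\frac{|U^{(n)}|}{|U-h_j-a_j\zeta|},\qquad1\le n\le4.$$
Since $\Gamma$ is a compact subset of the upper half-plane, the denominator is at least $C^{-1}(|U-h_j|+a_j)$. There are four kinds of interval on which $b_1$ can be nonzero.

1. *Plateaus $I_i$ with $i<j$.* Here $|U-h_j|\ge h_i/2$ and $|U^{(n)}|\le CK_i^{n-2}$. Thus $\varrho_n\le CK_j^{n-1}$.

2. *Plateaus $I_i$ with $j<i\le5j/4$.* Here $|U-h_j|\ge h_j/4$. Thus $\varrho_n\le CK_jK_i^{n-2}\le CK_j^{n-1/2}$.

3. *Ramps $\pm J_i$ with $i\notin\{j-1,j\}$.* Here $|U-h_j|\ge\max(h_i,h_j)/4$ and $|U^{(n)}|\le Ch_ii^{2n}$. Thus $\varrho_n\le C\min(1,2^{j-i})\,i^{2n}\le Cj^{2n}$.

4. *Ramps $\pm J_{j-1}$ and $\pm J_j$.* Here $|U-h_j|=hS(\tau)$, where $(h,\tau)$ is $(h_j,t)$ or $(h_{j+1},1-t)$, respectively. By (7),
$$\varrho_n\le Cj^{2n}\tau^{-2n}\frac{hS(\tau)}{hS(\tau)+a_j}.$$
For $\tau\ge j^{-3}$ this is at most $Cj^{8n}$. For $\tau\le j^{-3}$ it is at most $Cj^{8n}e^{-j^3}2^{j^2}$, by (6) and (7).

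In every case $|V^{(n)}/(V-\zeta)|=K_j^{-n}\varrho_n=o(1)$. On each of these intervals, $q_1$, $q_1'$ and $q_1''$ are fixed polynomials without constant term in the quotients $V^{(n)}/(V-\zeta)$, $1\le n\le4$. Each piece of $q_1$ vanishes to infinite order at the endpoints of its interval. The pieces therefore sum to a function of $W^{2,\infty}$ norm $o(1)$.

For the third bound, the monotonicity in (6) gives $|b_2|\le C$. A cell of level $i>5j/4$ has $z$-length $i2^{j-i}\le i2^{-i/5}\le1$. The support of $b_2$ occupies at most a fraction $4/j$ of such a cell. Hence $\int_I|b_2|^2\le C/j$ for every interval $I$ of length between 1 and 2. Partition the circle into such intervals and use $H^1(I)\subset L^\infty(I)$. This gives $\|b_2\psi\|\le Cj^{-1/2}\|\psi\|_{H^1}$, and (10) finishes the proof. ∎

### 3.4 The inviscid operator

Let $A_0=V+b_0R$. We claim that, for large $j$, its resolvent is bounded by $C$ on $\Gamma$, and its Riesz projection $\Pi_0$ has rank at least $M_j$.

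Let $E_l=(K_jy_{j,l}-2,\,K_jy_{j,l}+2)$ and $E=\bigcup_lE_l$. The function $b_0$ is supported in $E$. So $A_0$ is block triangular on $L^2(E)\oplus L^2(E^c)$. Its off-diagonal block has norm at most $C$. Its block on $L^2(E^c)$ is multiplication by the real function $V$, whose resolvent has norm at most $1/\operatorname{Im}\zeta$.

The kernel of $R$ is
$$\frac1{2\alpha}\sum_{p\in\mathbb Z}e^{-\alpha|z-z'+2\pi K_jp|}.$$
The centres of the $E_l$, together with their periodic images, are at mutual distance at least $j$. By Schur's test, the block of $A_0$ on $L^2(E)$ differs by $O(e^{-j})$ in norm from the direct sum of $M_j$ copies of $T_\alpha$.

By Lemma 2 and a Neumann series, the resolvent stays uniformly bounded on $\Gamma$ along the segment joining these two operators. The rank of the Riesz projection is constant along that segment. This proves the claim.

Since $A_0-\zeta=(V-\zeta)(1+q_0R)$, we also obtain
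$$\|(1+q_0R)^{-1}\|=\|1-(A_0-\zeta)^{-1}b_0R\|\le C. \tag{11}$$

### 3.5 Adding viscosity and the other scales

For $\mu>0$ and $t\in[0,1]$, define operators with domain $H^2$ by
$$A_{\mu,t}=V-i\mu D+(b_0+tb_1+tb_2)R,\qquad \mathcal H_\mu=V-\zeta-i\mu D .$$
We have $\operatorname{Im}\langle\mathcal H_\mu\varphi,\varphi\rangle\le-\operatorname{Im}\zeta\,\|\varphi\|^2$, and the corresponding bound for the adjoint. So $\mathcal H_\mu$ is invertible, with $\|\mathcal H_\mu^{-1}\|\le1/\operatorname{Im}\zeta$.

Put $q=q_0+tq_1$. From $\mathcal H_\mu qR=(b_0+tb_1)R-i\mu DqR$ we get the factorization
$$A_{\mu,t}-\zeta=\mathcal H_\mu X_{\mu,t},\qquad X_{\mu,t}=1+qR+\mathcal H_\mu^{-1}\big(i\mu DqR+tb_2R\big). \tag{12}$$
By Lemma 4 and (10),
$$\|X_{\mu,t}-(1+q_0R)\|\le C\mu+o(1).$$
By (11), there are $\mu_0\in(0,1]$ and $j_0$ such that $X_{\mu,t}$ has a uniformly bounded inverse on $L^2$ whenever $j\ge j_0$ and $0<\mu\le\mu_0$. Since $X_{\mu,t}-1$ maps $L^2$ into $H^2$, the operator $X_{\mu,t}$ is also a bijection of $H^2$.

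Thus $\Gamma$ lies in the resolvent set of $A_{\mu,t}$ for all $(\mu,t)\in(0,\mu_0]\times[0,1]$. On this connected set, $A_{\mu,t}$ depends continuously on the parameters as a map $H^2\to L^2$, and it has compact resolvent. Its Riesz projections $\Pi_{\mu,t}$ therefore have a constant finite rank.

To bound this rank from below, fix $j$, take $t=0$, and let $\mu\to0$. For $g=(V-\zeta)\phi$ with $\phi\in H^2$,
$$\mathcal H_\mu^{-1}g=\phi+i\mu\mathcal H_\mu^{-1}D\phi\longrightarrow\phi .$$
Such $g$ are dense, so $\mathcal H_\mu^{-1}\to(V-\zeta)^{-1}$ strongly. Also $X_{\mu,0}\to1+q_0R$ in norm. By (12) and dominated convergence on $\Gamma$, we get $\Pi_{\mu,0}\to\Pi_0$ strongly.

Rank is lower semicontinuous under strong convergence. Hence
$$\operatorname{rank}\Pi_{\mu,1}\ge M_j\qquad\text{for all }0<\mu\le\mu_0 .$$

If $\nu^2\le\mu_0a_j/K_j$, then the parameter $\mu$ in (9) is at most $\mu_0$. So each integer $k\in[K_j,\alpha_1K_j]$ contributes at least $M_j$ unstable eigenvalues. There are at least $(\alpha_1-1)K_j$ such integers, and $M_j\ge K_j/(3j^3)$ for large $j$. Lemma 1 now proves Proposition 3. ∎

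### 3.6 Choice of amplitudes

**(a)** Take $a_j=K_j^{-2-s}/j$. Then (6) holds, and $f\in C^s$ by (8). For small $\nu$, let $j$ be the largest integer with $jK_j^{3+s}\le\mu_0\nu^{-2}$. Then $j\le C|\log\nu|$ and $K_j\ge C^{-1}(\nu^{-2}/j)^{1/(3+s)}$. Proposition 3 gives
$$\dim_H\mathcal A\ge C^{-1}\nu^{-4/(3+s)}|\log\nu|^{-3-2/(3+s)}.$$
Since $3+2/(3+s)<4$, this proves (a).

**(b)** Put $\theta_j=\sup_{\nu\le2^{-j}}\theta(\nu)$, so that $\theta_j\to0$. Choose a nondecreasing sequence $\sigma_j\to\infty$ with $1\le\sigma_j\le j-2$ and with $2/(3+\sigma_{j+1})\ge\theta_j$ for large $j$. Take $a_j=K_j^{-2-\sigma_j}$. Then (6) holds, and $f\in C^\infty$ by (8).

For small $\nu$, let $j$ be the largest integer with $K_j^{3+\sigma_j}\le\mu_0\nu^{-2}$. Then $\nu\le2^{-j}$, so
$$K_{j+1}>(\mu_0\nu^{-2})^{1/(3+\sigma_{j+1})}\ge\mu_0\,\nu^{-\theta(\nu)}.$$
As $\nu\to0$ we have $j\to\infty$, and eventually $\kappa K_j^2/j^3\ge K_{j+1}/\mu_0$. Proposition 3 proves (b). ∎

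## 4. Proof of Theorem 2

Write $c=m_2\ne0$. For $\nu\ge0$, let $w=w_\nu$ be the mean-zero periodic solution of $cw'-\nu w''=F$. Its Fourier coefficients are $\hat F(l)/(icl+\nu l^2)$ for $l\neq0$. So $w_\nu\to w_0$ in $C^\infty$ as $\nu\to0$, and $cw_0'=F$.

The flow $(m_1+w(y),c)$ is a steady solution of (1) with mean $m$. In (4), $m_1$ only shifts the spectrum by an imaginary number, so we may take $m_1=0$.

**Step 1: the growth coefficient.** Let $g(p)=(1+p^2)^{-1}$. For $\beta\in\mathbb R$ put
$$p(y)=\beta-w(y)/c,\qquad\gamma_\nu(\beta)=\frac1{4\pi}\int_{\mathbb T}w'''g'(p)\,dy .$$
Since $p'=-w'/c$, two integrations by parts give
$$\gamma_\nu(\beta)=\frac1{4\pi c}\int w''w'g''(p)\,dy=\frac1{8\pi c^2}\int(w')^3g'''(p)\,dy .$$
As $|p|\to\infty$ we have $p^5g'''(p)\to-24$. Therefore
$$\lim_{\beta\to\pm\infty}\beta^5\gamma_0(\beta)=-\frac3{\pi c^5}\int F^3\ne0 .$$
So $\gamma_0$ is positive somewhere. Fix a compact interval $I$ of positive length and $\gamma_*>0$ such that $\gamma_\nu\ge\gamma_*$ on $I$ for all small $\nu$.

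We consider integers $k,n$ with
$$k_0\le k\le(\delta/\nu)^{1/4},\qquad\beta=n/k\in I, \tag{13}$$
where $k_0$ is large and $\delta\in(0,1]$ is small. The constants below depend only on $F$, $c$ and $I$.

**Step 2: one eigenvalue for each pair $(k,n)$.** Let $\Phi$ be a periodic primitive of $w/c$. Conjugation by $e^{ik\Phi}$ is unitary and cancels the term $-ikw$ in (4):
$$e^{ik\Phi}L_ke^{-ik\Phi}=\Lambda+B,\qquad\Lambda=\nu\partial_y^2-c\,\partial_y,$$
where
$$\|Bh\|\le C\nu k\|h'\|+C(\nu k^2+k^{-1})\|h\| .$$

The operator $\Lambda$ is normal, with eigenfunctions $e^{ily}$ and eigenvalues $-icl-\nu l^2$. We have $\nu n^2\le Ck^{-2}$. So, for large $k_0$ and $\lambda$ on the circle $|\lambda+icn|=|c|/2$,
$$|\lambda+icl+\nu l^2|\ge\tfrac{|c|}4(1+|l-n|)\qquad(l\in\mathbb Z).$$
It follows that
$$\|(\lambda-\Lambda)^{-1}\|\le C,\qquad\|\partial_y(\lambda-\Lambda)^{-1}\|\le Ck,\qquad\|B(\lambda-\Lambda)^{-1}\|\le C/k .$$

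Let $\Pi$ be the Riesz projection of $\Lambda+B$ for this circle. The identity
$$(\lambda-\Lambda-B)^{-1}=(\lambda-\Lambda)^{-1}\big(1-B(\lambda-\Lambda)^{-1}\big)^{-1}$$
shows that $\Pi$ is within $C/k$ of the orthogonal projection onto $e^{iny}$, and that $\|\partial_y\Pi\|\le Ck$. In particular $\Pi$ has rank one.

Undoing the conjugation, we obtain an eigenvalue $\lambda_{k,n}$ of $L_k$ with $|\lambda_{k,n}+icn|<|c|/2$. It has an eigenfunction $\varphi$ with
$$\|\varphi-\varphi_0\|\le C/k,\qquad\|\varphi'\|\le Ck,\qquad\varphi_0=(2\pi)^{-1/2}e^{i(ny-k\Phi)}. \tag{14}$$
For fixed $k$ these eigenvalues lie in disjoint discs, so they are distinct.

**Step 3: the real part.** Put $\psi=D_k^{-1}\varphi$. Take the real part of $\langle L_k\varphi,\varphi\rangle$, substitute $\varphi=k^2\psi-\psi''$ in the nonlocal term, and integrate by parts. This gives
$$\operatorname{Re}\lambda_{k,n}\,\|\varphi\|^2=-\nu\big(\|\varphi'\|^2+k^2\|\varphi\|^2\big)+k\operatorname{Im}\int w'''\,\psi\,\overline{\psi'}\,dy. \tag{15}$$

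Since $\varphi_0'=ikp\varphi_0$, we have $D_k\big(k^{-2}g(p)\varphi_0\big)=\varphi_0+O(k^{-1})$. Now use (14) together with $\|D_k^{-1}\|\le k^{-2}$ and $\|\partial_yD_k^{-1}\|\le k^{-1}$. With errors in $L^2$,
$$\psi=k^{-2}g(p)\varphi_0+O(k^{-3}),\qquad\psi'=ik^{-1}p\,g(p)\varphi_0+O(k^{-2}).$$
Because $g'=-2pg^2$ and $|\varphi_0|^2=1/(2\pi)$, the last term in (15) equals $k^{-2}\gamma_\nu(\beta)+O(k^{-3})$. Therefore
$$k^2\operatorname{Re}\lambda_{k,n}\,\|\varphi\|^2\ge\gamma_*-\frac Ck-C\nu k^4\ge\gamma_*-\frac C{k_0}-C\delta .$$
This is positive for large $k_0$ and small $\delta$.

For small $\nu$, the number of pairs satisfying (13) is at least
$$\sum_{k_0\le k\le(\delta/\nu)^{1/4}}(|I|k-1)\ge\kappa\nu^{-1/2}.$$
Lemma 1 completes the proof. For the example, $\int(\cos y+\cos2y)^3dy=3\pi/2$. ∎

## 5. Proof of Theorem 3

The logarithm in (2) comes from a pointwise estimate of $\sum_j|v[\varphi_j]|^2$ for an orthonormal family. We avoid that quantity by expanding the trace in the Fourier basis and applying Bessel's inequality.

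**Lemma 5.** Let $\varphi_1,\dots,\varphi_N\in H^1$ be orthonormal in $\dot L^2(\mathbb T^2)$, and put $Y=\sum_j\|\nabla\varphi_j\|^2$. Then $Y\ge N^2/16$. Moreover, for every vector field $a\in L^2$,
$$\Big|\sum_{j=1}^N\langle a\cdot v[\varphi_j],\varphi_j\rangle\Big|\le3\,\|a\|\,Y^{1/4}.$$

*Proof.* Enumerate $\mathbb Z^2\setminus\{0\}$ as $n_1,n_2,\dots$ in order of nondecreasing length. Counting lattice points in a square gives
$$l\le(2|n_l|+1)^2-1\le8|n_l|^2. \tag{16}$$
Let $e_l=(2\pi)^{-1}e^{in_l\cdot(x,y)}$ and
$$\rho_l=\Big(\sum_j|\langle\varphi_j,e_l\rangle|^2\Big)^{1/2}.$$
By Bessel's inequality and Parseval's identity,
$$0\le\rho_l\le1,\qquad\sum_l\rho_l^2=N,\qquad\sum_l|n_l|^2\rho_l^2=Y .$$
Hence $Y\ge\sum_{l\le N}|n_l|^2\ge\max(1,N^2/16)$.

Write $\mathcal K\varphi=a\cdot v[\varphi]$. The field $v[e_l]$ has constant modulus $1/(2\pi|n_l|)$, so
$$\|\mathcal Ke_l\|\le\frac{\|a\|}{2\pi|n_l|}.$$
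Since $\varphi_j\in H^1$, the series $\mathcal K\varphi_j=\sum_l\langle\varphi_j,e_l\rangle\mathcal Ke_l$ converges absolutely in $L^2$. Apply the Cauchy–Schwarz inequality in $j$, and then Bessel's inequality to $\mathcal Ke_l$:
$$\Big|\sum_j\langle\mathcal K\varphi_j,\varphi_j\rangle\Big|\le\sum_l\Big|\sum_j\langle\varphi_j,e_l\rangle\langle\mathcal Ke_l,\varphi_j\rangle\Big|\le\sum_l\rho_l\|\mathcal Ke_l\|\le\frac{\|a\|}{2\pi}\sum_l\frac{\rho_l}{|n_l|}.$$

Let $J=\lceil\sqrt Y\rceil$, so that $\sqrt Y\le J\le2\sqrt Y$. By (16),
$$\sum_{l\le J}\frac{\rho_l}{|n_l|}\le\sum_{l\le J}\sqrt{8/l}\le4\sqrt{2J}\le8Y^{1/4},$$
and
$$\sum_{l>J}\frac{\rho_l}{|n_l|}\le Y^{1/2}\Big(\sum_{l>J}|n_l|^{-4}\Big)^{1/2}\le8\sqrt{Y/J}\le8Y^{1/4}.$$
Since $16/(2\pi)<3$, the lemma follows. ∎

*Proof of Theorem 3.* The transport term $u\cdot\nabla$ is skew-symmetric and contributes nothing to the trace. Lemma 5 with $a=\nabla\omega$, followed by Young's inequality, gives
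$$\begin{aligned}\sum_{j=1}^N\langle L_\omega\varphi_j,\varphi_j\rangle&\le-\nu Y+3\|\nabla\omega\|Y^{1/4}\\&\le-\frac\nu2Y+\frac34(2\nu)^{-1/3}\big(3\|\nabla\omega\|\big)^{4/3}\\&\le-\frac{\nu N^2}{32}+3\nu^{-1/3}\|\nabla\omega\|^{4/3}.\end{aligned}$$
Average in time and use Hölder's inequality:
$$Q(N)\le3\nu^{-1/3}Z^{2/3}-\frac{\nu N^2}{32}.$$
By (3),
$$\dim_F\mathcal A\le\sqrt{96}\,(Z/\nu^2)^{1/3}\le10\,(Z/\nu^2)^{1/3}.$$

Finally, the enstrophy balance gives
$$\frac d{dt}\|\omega\|^2+\nu\|\nabla\omega\|^2\le\frac{\|f\|^2}{\nu}.$$
Since $\mathcal A$ is bounded in $\dot L^2$, we obtain $Z\le\|f\|^2/\nu^2$, that is, $Z/\nu^2\le G^2$. ∎

## References

- [ABC] D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
- [A] V. I. Arnold, *Kolmogorov's hydrodynamic attractors*, Proc. Roy. Soc. London A 434 (1991).
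- [BV] A. V. Babin, M. I. Vishik, *Attractors of partial differential evolution equations and estimates of their dimension*, Russian Math. Surveys 38 (1983).
- [BKGP] D. W. Boutros, K. V. Kiran, J. D. Gibbon, R. Pandit, *The global attractor of the Toner–Tu–Swift–Hohenberg equations of active turbulence and its properties*, arXiv:2601.18233.
- [C] M. Cadiot, *The Navier–Stokes equations are chaotic*, arXiv:2612.09214.
- [CI] V. V. Chepyzhov, A. A. Ilyin, *On the fractal dimension of invariant sets; applications to Navier–Stokes equations*, Discrete Contin. Dyn. Syst. 10 (2004).
- [CFT] P. Constantin, C. Foias, R. Temam, *On the dimension of the attractors in two-dimensional turbulence*, Physica D 30 (1988).
- [DG] C. R. Doering, J. D. Gibbon, *Note on the Constantin–Foias–Temam attractor dimension estimate for two-dimensional turbulence*, Physica D 48 (1991).
- [H] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
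- [KISZ] A. Kostianko, A. Ilyin, D. Stone, S. Zelik, *Multi-vortices and lower bounds on the attractor dimensions for 2D Navier–Stokes equations*, arXiv:2507.04645.
- [L] V. X. Liu, *A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier–Stokes equations*, Comm. Math. Phys. 158 (1993).
- [M] C. Marchioro, *An example of absence of turbulence for any Reynolds number*, Comm. Math. Phys. 105 (1986).
- [MS] L. D. Meshalkin, Ya. G. Sinai, *Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid*, J. Appl. Math. Mech. 25 (1961).
- [MGV] R. Mukherjee, J. D. Gibbon, D. Vincenzi, *Forcing regimes in the two-dimensional Navier–Stokes equations*, arXiv:2512.15188.
- [RW] M. Rakotomalala, O. de Wit, *Existence and dimensional lower bound for the global attractor of a PDE model for ant trail formation*, arXiv preprint, April 2025.
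- [T] R. Temam, *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, 2nd ed., Springer, 1997.
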